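\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Bun}{\mathfrak B}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
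\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Katz--Sarnak law for cusp forms]{The Katz--Sarnak law for unramified
cusp forms on $\PGL(n)$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the family of all everywhere unramified cuspidal automorphic
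representations $\pi$ of $\PGL(n)$ over the function field of a curve, and let the
field of constants grow. Let $r$ be any non-trivial irreducible representation of
$\SL(n)$. In odd characteristic, and for genus above an explicit bound, we prove that
the zeros of $L(s,\pi,r)$ become distributed like the eigenvalues of a random matrix
in $\SU(N)$, $\SO(N)$ or $\USp(N)$, according to the Frobenius--Schur indicator
of $r$. This is the law predicted by Katz and Sarnak. It was previously known for
algebraic families and for families of twists by characters. We first show, by the
method of Finis, Lapid and M\"uller, that the continuous spectrum is negligible.
We then use Hecke eigensheaves to attach a monodromy group to the family.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over
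a finite field $k=\F_q$. For $m\ge1$ let $k_m$ be the extension of $k$ with $Q=q^m$
elements, and put $X_m=X\otimes k_m$ and $\bar X=X\otimes\bar k$. Fix $n\ge2$. We
denote by $\Pi_m$ the finite set of everywhere unramified cuspidal automorphic
representations of $G=\PGL(n)$ over the function field of $X_m$. Each $\pi\in\Pi_m$
has a Satake parameter $t_x(\pi)$ in $\SL(n,\C)$ at every closed point $x$ of $X_m$.
A non-trivial irreducible representation $r$ of $\SL(n)$, fixed from now on, gives
the Langlands $L$-function
\[
L(s,\pi,r)=\prod_x\det\bigl(1-Q^{-s\deg x}\,r(t_x(\pi))\bigr)^{-1}.
\]
Our subject is the distribution of its zeros as $\pi$ ranges over $\Pi_m$ and
$m\to\infty$.

To formulate the question, fix a prime $\ell\nmid q$ and identify $\Ql$ with $\C$. By
the theorem of Drinfeld and Lafforgue \cite{Laf}, $\Pi_m$ is in bijection with the set
of irreducible $\ell$-adic local systems $E_\pi$ on $X_m$ of rank $n$ and trivial
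determinant, and these are pure of weight zero. Let $\Pi_m^*$ be the set of $\pi$ for
which $E_\pi$ is geometrically irreducible and $H^0(\bar X,r(E_\pi))=0$. For such
$\pi$ the space
\[
V_\pi=H^1(\bar X,r(E_\pi))(\tfrac12)\qquad\text{has dimension}\qquad N=(2g-2)\dim r,
\]
and if $\Theta_\pi$ denotes the geometric Frobenius of $k_m$ acting on it, then
\[
L(s,\pi,r)=\det(1-Q^{1/2-s}\Theta_\pi).
\]
The eigenvalues of $\Theta_\pi$ have absolute value one \cite{Del}, so they define a
conjugacy class in $\mathrm U(N)$. This class is subject to two constraints. First,
$\det\Theta_\pi=1$, because an unramified local system with trivial determinant has
root number one \cite{Lau}. Second, if $r$ is self-dual, then $\Theta_\pi$ preserves
the cup product on $V_\pi$. Hence the class meets the group
\[
\cG_r=\begin{cases}\SU(N),&\text{if $r$ is not self-dual,}\\
\SO(N),&\text{if $r$ is symplectic,}\\
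\USp(N),&\text{if $r$ is orthogonal.}\end{cases}
\]
Katz and Sarnak \cite{KS1,KS2} proposed that the zeros in any natural family of
$L$-functions follow the eigenvalue law of a compact classical group. For families
cut out of the automorphic spectrum by local conditions, which are called
\emph{harmonic} families in \cite{SST}, the expected type is read off from the
Frobenius--Schur indicator \cite{ShT,SST}. In our setting the prediction is that the
classes $\Theta_\pi$ become equidistributed for the Haar measure of $\cG_r$.

For families parametrized by the points of a variety, statements of this kind follow
from Deligne's equidistribution theorem and the computation of a monodromy group.
Many cases are treated in \cite{KS1,Kat05}. A harmonic family has in general no
parameter variety. For $\GL(1)$, Katz found a substitute for the monodromy group in
the convolution of perverse sheaves on $\mathbb G_m$ \cite{Kat12}, and
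Forey--Fres\'an--Kowalski extended his theory to all connected commutative algebraic
groups \cite{FFK}. Together with \cite{Kat13,Saw}, this covers large classes of
families of twists by Hecke characters.

For non-abelian groups the known results concern Hecke operators of small support.
The unramified cusp forms on $\GL(n)$ were counted by Drinfeld \cite{Dri81} for $n=2$
and by Yu \cite{Yu} in general (see \cite{Yu2} for tame ramification in rank two).
Sawin--Templier \cite{SaT} studied averages of Hecke eigenvalues in harmonic families
under extension of the constants, by sheaf-theoretic methods. Over number fields,
Iwaniec--Luo--Sarnak \cite{ILS} and Shin--Templier \cite{ShT} confirmed the predicted
density of low-lying zeros for test functions with restricted Fourier support. We
know of no harmonic family on a non-trivial semisimple group for which the full law
had been established.

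Let $(\lambda_1\ge\dots\ge\lambda_n)$ be the highest weight of $r$, and put
$b=\lambda_1-\lambda_n$. Set $c=4b$ if $r$ is the standard or the adjoint
representation, and $c=b\max(4,\dim r)$ otherwise. Our main result is the following.

\begin{theorem}\label{thm: main}
Suppose that $q$ is odd and $g\ge4c+5$. Then $\abs{\Pi_m^*}/\abs{\Pi_m}\to1$ as
$m\to\infty$, and for every continuous class function $\phi$ on $\mathrm U(N)$ we have
\[
\lim_{m\to\infty}\frac1{\abs{\Pi_m^*}}\sum_{\pi\in\Pi_m^*}\phi(\Theta_\pi)
=\int_{\cG_r}\phi(\gamma)\,d\gamma,
\]
where $d\gamma$ is the Haar probability measure. If $\phi$ is a character, the error
is $O(Q^{-1/4})$, with a constant depending on $X$, $r$ and $\phi$.
\end{theorem}

For the standard $L$-functions the condition is $g\ge21$, whatever the value of $n$.
The group is then $\SO(4g-4)$ for $n=2$ and $\SU(n(2g-2))$ for $n\ge3$. For the
adjoint $L$-functions the condition is $g\ge37$, and the group is symplectic.

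The elements of $\cG_r$ which have the eigenvalue $1$ or a repeated eigenvalue form a
closed set of measure zero. The theorem therefore has the following consequence.

\begin{corollary}
Under the assumptions of Theorem \ref{thm: main}, the proportion of $\pi\in\Pi_m$ for
which $L(\frac12,\pi,r)\ne0$ and all zeros of $L(s,\pi,r)$ are simple tends to one.
For every real $\kappa>0$, the average of $\abs{L(\frac12,\pi,r)}^\kappa$ over
$\Pi_m^*$ tends to $\int_{\cG_r}\abs{\det(1-\gamma)}^\kappa\,d\gamma$, in accordance
with the model of Keating and Snaith \cite{KeS}.
\end{corollary}

\begin{remark}
It matters that the central character is fixed. If it were allowed to vary, the family
would be a union of large families of twists, and the standard $L$-functions could be
approached through \cite{FFK}. Within $\Pi_m$ each representation has only a bounded
number of twists.
\end{remark}

A character of degree $a$, evaluated at $\Theta_\pi$, is the eigenvalue of a Hecke
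operator supported on divisors of degree $a$. If $a$ is small compared with $g$, then
only the identity contributes to the kernel of this operator at a general point of the
diagonal. This \emph{geometric limit property} is proved in \S\ref{sec: geometric}.
The difficulty is that the theorem involves all $a$. For large $a$ the eigenvalue on
the constant functions is already larger than the size of the family.

We start from the method by which Finis, Lapid and M\"uller \cite{FLM} solved the
limit multiplicity problem for principal congruence subgroups of $\GL(n)$. They bound
the continuous spectrum by the number of inducing data on proper Levi subgroups,
multiplied by a measure of the complexity of the intertwining operators. The first
factor saves a power. The second is controlled by Rankin--Selberg $L$-functions and by
the degrees of certain rational functions. Over a function field the Rankin--Selberg
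$L$-functions are themselves rational of bounded degree, and the argument bounds the
\emph{rank} of the continuous part of the kernel. The resulting \emph{spectral limit
property} (Proposition \ref{prop: spectral}) says that the projector onto our family
is close to the identity in the normalized Hilbert--Schmidt norm. It can therefore be
tested against any kernel of bounded norm, however large its support.

To produce such kernels we write the Hecke operators as trace functions of pure
complexes. The part in perverse degree zero has bounded norm. Using the Hecke
eigensheaves of \cite{Dri83,FGV,Gai04}, which are reviewed in \S\ref{sec: review}, we
show that all other parts annihilate the family (Lemma \ref{lem: shifted}). The
average of a character is then governed by the multiplicity of the diagonal in the
corresponding complex. An algebraic result proved in \S\ref{sec: tensors} expresses
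these multiplicities through the invariants of a reductive group. Finally, as in the
work of Larsen and Katz \cite{Kat05}, the group is identified from a single moment of
small order, which the geometric limit property provides.

We close with some comments on the hypotheses. The bound on $g$ is not meant to be
optimal, and the parity of $q$ is used only in Lemma \ref{lem: generic}. To allow
ramification one would need the corresponding eigensheaves. As in \cite{KS1}, the
size of the constant field tends to infinity first, and we prove nothing about the
limit $g\to\infty$ over a fixed field.

\section{The geometric limit property}\label{sec: geometric}

Here we evaluate Hecke kernels of small support on the diagonal. The assumptions of
Theorem \ref{thm: main} are in force for the rest of the paper.

\subsection{Notation}
Implied constants may depend on all data which are fixed over $k$, but never on $m$ or
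on an automorphic representation.

Let $\Bun$ be the stack of $G$-bundles on $X$. It is smooth of dimension
\[
d=(n^2-1)(g-1),
\]
and has $n$ geometrically irreducible components $\Bun^e$, $e\in\Z/n\Z$. The
isomorphism classes in $\Bun^e(k_m)$ are the vector bundles of rank $n$ and degree $e$
on $X_m$, taken up to twist by $\Pic^0(k_m)$. We identify $\Bun(k_m)$ with
$G(F)\backslash G(\A)/G(\cO)$, where $F$ is the function field of $X_m$ and
$\cO\subset\A$ is the ring of integral adeles. The Haar measure gives $G(\cO)$ volume
one. Thus a point $\cV$ has mass $\abs{\Aut\cV}^{-1}$, the automorphisms being those
of the $G$-bundle.

An element $h$ of the spherical Hecke algebra of $G(\A)$ acts on $L^2(\Bun(k_m))$ by a
bounded normal operator $T(h)$, with adjoint $T(h^*)$. Its Satake transform $\hat h$
is a function of the parameters $(t_x)_x$. The double cosets of $G(\cO)$ are indexed
by families $(\mu^x)_x$ of dominant coweights. Put
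\[
\nu(\mu)=\tfrac1n(\mu_1+\dots+\mu_n)-\mu_n .
\]
We say that $h$ has \emph{size} at most $y$ if $\sum_x\deg(x)\nu(\mu^x)\le y$ on its
support. The function $\nu$ is additive, and non-decreasing for the dominance order.
Hence the size is subadditive under convolution.

For $j\ge1$ define $h_j$ by
\[
\hat h_j=\sum_{\deg x\mid j}\deg(x)\,\tr r(t_x^{j/\deg x}).
\]
Since $\nu(\lambda)+\nu(\lambda^*)=b$, where $\lambda^*$ is the highest weight of
$r^\vee$, the element $h_jh_j^*$ has size at most $jb$. By the Lefschetz formula,
\begin{equation}\label{eq: lefschetz}
\hat h_j(\pi)=\sum_{i=0}^2(-1)^i\tr\bigl(\mathrm{Frob}_{k_m}^j\mid
H^i(\bar X,r(E_\pi))\bigr),\qquad\pi\in\Pi_m.
\end{equation}
In particular, $\hat h_1(\pi)=-Q^{1/2}\tr\Theta_\pi$ for $\pi\in\Pi_m^*$.

\subsection{Twisted endomorphisms of a general bundle}
For a vector bundle $\cV$ let $\ad\cV=\mathcal End(\cV)/\cO_X$.

\begin{lemma}\label{lem: generic}
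For every rank $n\ge1$ and every degree, the vector bundles $\cV$ on $\bar X$ such that
\begin{equation}\label{eq: generic}
H^0(\ad\cV\otimes A)=0\quad\text{for all line bundles $A$ of degree at most $c$}
\end{equation}
form a dense open substack.
\end{lemma}

\begin{proof}
It is enough to consider $\deg A=c$. The condition is open because $\Pic^c$ is proper.
The stack of bundles of given rank and degree is irreducible, so we need only find one
example. We use induction on $n$, the case $n=1$ being trivial. Consider extensions
\[
0\to L\to\cV\to\cW\to0,
\]
where $L$ is a line bundle and $\cW$ is semistable and satisfies \eqref{eq: generic}.
Write $\mu(\cW)$ for the slope and $\theta=\mu(\cW)-\deg L$. With $\deg\cV$ prescribed,
we can arrange that $c<\theta\le c+n/(n-1)$. The class $\eta$ of the extension lies in
$H^1(\cW^\vee\otimes L)$, a space of dimension $(n-1)(g-1+\theta)$. The bundle
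$\ad\cV$ has an increasing filtration with successive quotients $\cW^\vee\otimes L$,
$\mathcal End(\cW)$ and $L^{-1}\otimes\cW$. Let $\varphi\in H^0(\ad\cV\otimes A)$, and
let $s$ be its image in $\Hom(L,\cW\otimes A)$.

We claim that $s=0$ if $\cW$ and $\eta$ are general. Suppose first that $n\ge3$, and
put $a=n-1$. The stack of bundles $\cW$ equipped with a line subbundle of degree $f$
has dimension $(a^2-a+1)(g-1)+a(\mu(\cW)-f)$. For $f\ge\deg L-c$ this is less than
$a^2(g-1)$, since
\[
\mu(\cW)-f\le2c+\tfrac32<\tfrac12(g-1)\le\tfrac{a-1}a(g-1).
\]
So a general $\cW$ has no such subbundle, and $s=0$. Suppose now that $n=2$ and
$s\ne0$. The connecting homomorphism of the filtration sends $s$ to
$\pm2s\eta\in H^1(A)$. As $q$ is odd, $s\eta=0$. The kernel of multiplication by $s$
on $H^1(\cW^\vee\otimes L)$ has dimension at most $\theta+c$, and depends only on the
divisor of $s$, which has degree $\theta+c$. The union of these kernels has dimension
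at most $2(\theta+c)<g-1+\theta$. A general $\eta$ avoids it, and the claim follows.

Hence $\varphi$ has an image in $H^0(\mathcal End(\cW)\otimes A)$. By the induction
hypothesis this image is a scalar $s'\in H^0(A)$, and the next connecting homomorphism
gives $s'\eta=0$. If $s'\ne0$, this confines $\eta$ to a union of dimension at most
$(n-1)c+c<(n-1)(g-1+\theta)$. Thus $s'=0$ for general $\eta$. Then $\varphi$ lies in
$\Hom(\cW,L\otimes A)$, which vanishes because $\cW$ is semistable and $\theta>c$.
\end{proof}

A $G$-bundle satisfying \eqref{eq: generic} has trivial automorphism group scheme. We
may therefore fix a dense open substack $S\subset\Bun^1$ which is an affine scheme
over $k$ and on which \eqref{eq: generic} holds. Note that
$\abs{S(k_m)}=Q^d(1+O(Q^{-1/2}))$. For $\cV\in S(k_m)$ the characteristic function
$\one_\cV$ is a unit vector of $L^2(\Bun(k_m))$.

\subsection{Moments of small order}
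Put $M=105$ if $r$ is self-dual, and $M=24$ otherwise. These are the eighth absolute
moments of the real and of the complex standard Gaussian.

\begin{proposition}[Geometric limit property]\label{prop: geometric}
Let $\cV\in S(k_m)$. If $h$ has size at most $c$, then
$(T(h)\one_\cV,\one_\cV)=h(1)$. Consequently, uniformly in $\cV$,
\begin{gather}
\norm{T(h_1)^4\one_\cV}^2=(M+o(1))\,Q^4,\label{eq: eighth}\\
\norm{T(h_j)\one_\cV}^2\ll Q^j\qquad\text{if }jb\le c.\label{eq: second}
\end{gather}
\end{proposition}

\begin{proof}
If $y\in G(\A)$ represents $\cV$, the inner product equals
$\sum_{\gamma\in G(F)}h(y^{-1}\gamma y)$. Lift an element $\gamma$ which contributes to
$\GL(n,F)$, and view it as a rational automorphism of the vector bundle $\cV$. Let
$\mu^x_1\ge\dots\ge\mu^x_n$ be the valuations of its elementary divisors at $x$. Then
$\gamma$ maps $\cV$ to $\cV\otimes A$, where $A=\cO_X(-\sum_x\mu^x_n\,x)$. The divisor
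of $\det\gamma$ has degree zero, so $\deg A=\sum_x\deg(x)\nu(\mu^x)\le c$. By
\eqref{eq: generic}, $\gamma$ is a scalar. This proves the first assertion.

By the Plancherel formula, $h(1)$ is the expectation of $\hat h$ when the $t_x$ are
independent random conjugacy classes in $\SU(n)$, the law of $t_x$ having density
$1+O(Q^{-\deg x})$ with respect to Haar measure \cite{Mac}. The variables
$Y_x=\tr r(t_x)$ are bounded and have mean $O(Q^{-\deg x})$. Up to the same error,
$\abs{Y_x}^2$ has mean one, and $Y_x^2$ has mean one or zero according as $r$ is
self-dual or not. There are $Q+O(Q^{1/2})$ points of degree one, and expanding
$\abs{\sum_{\deg x=1}Y_x}^8$ gives \eqref{eq: eighth}. In $\hat h_j$, the points of
degree $j$ contribute a variable of mean $O(1)$ and variance $O(Q^j)$. The other
points contribute $O(Q^{j/2})$. This gives \eqref{eq: second}.
\end{proof}

\section{The spectral limit property}\label{sec: spectral}

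We next show that almost all of the spectrum seen from $S$ belongs to $\Pi_m^*$.

\subsection{Statement}
An unramified cusp form on $\GL(a)$ vanishes at every bundle having two consecutive
Harder--Narasimhan slopes which differ by more than $2g-2$ (cf.~\cite{Har}). Indeed,
the corresponding group of extensions is zero, so the value of the form is
proportional to a constant term. Fix a quasi-compact open substack $\Bun_0\supset S$
of $\Bun$ which contains all bundles without such a gap, and put $\fU=S\times\Bun_0$.
For functions on $\fU(k_m)$ we use the normalized Hilbert--Schmidt product
\[
\sprod{t}{t'}=Q^{-d}\sum_{\cV\in S(k_m)}\ \sum_{\cV'\in\Bun_0(k_m)}
\frac{t(\cV,\cV')\,\overline{t'(\cV,\cV')}}{\abs{\Aut\cV'}},
\qquad\norm{t}_2=\sprod tt^{1/2}.
\]
Let $\one_\Delta$ be the characteristic function of the diagonal of $S\times S$. For
$\pi\in\Pi_m$ let $f_\pi$ be a spherical vector of norm one, and set
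\[
p_m(\cV,\cV')=\sum_{\pi\in\Pi_m^*}f_\pi(\cV)\overline{f_\pi(\cV')},
\qquad w_\pi=\sum_{\cV\in S(k_m)}\abs{f_\pi(\cV)}^2 .
\]

\begin{proposition}[Spectral limit property]\label{prop: spectral}
We have
\[
\norm{p_m-\one_\Delta}_2^2\ll Q^{-1}\qquad\text{and}\qquad
\sum_{\pi\in\Pi_m^*}\abs{w_\pi-\tfrac1n}\ll Q^{d-1/2}.
\]
Both $\Pi_m$ and $\Pi_m^*$ have $nQ^d(1+O(Q^{-1/2}))$ elements.
\end{proposition}

As in \cite[\S7]{FLM}, the proof combines a count of inducing data with a bound for
the contribution of each of them. We take up these two points in turn.

\subsection{The number of inducing data}
We use the following consequence of the work of Schiffmann \cite{Sch} and Mellit
\cite{Mel} (see also \cite{Yu}): the number of geometrically indecomposable vector
bundles on $X_m$ of rank $a$ and any given degree is
$Q^{a^2(g-1)+1}(1+O(Q^{-1/2}))$.

\begin{lemma}\label{lem: count}
\begin{enumerate}
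\item The number of isomorphism classes of $k_m$-points of $\Bun_0\cap\Bun^1$ outside
$S$ is $O(Q^{d-1/2})$.
\item Up to twist by characters $z^{\deg}$, the number of unramified cuspidal
representations of $\GL(a,\A)$ whose central character has a given restriction to
$\Pic^0(k_m)$ is $O(Q^{(a^2-1)(g-1)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a bounded family of bundles of rank $a$ and given degree, stable under
twisting by $\Pic^0$. Every bundle on $X_m$ is a sum of direct images of geometrically
indecomposable bundles over finite extensions of $k_m$, and in our family the degrees
of the summands are bounded. The bundles whose geometric summands have ranks
$a_1,\dots,a_s$ therefore number $O(Q^{\sum_i(a_i^2(g-1)+1)})$. For $s\ge2$ this is
$O(Q^{a^2(g-1)})$. So the family has at most $Q^{a^2(g-1)+1}(1+O(Q^{-1/2}))$ members
over $k_m$. The group $\Pic^0(k_m)$ has order $Q^g(1+O(Q^{-1/2}))$, and it acts with
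stabilizers of order at most $a^{2g}$.

For $a=n$ and degree one, the bundles lying over $S(k_m)$ form free orbits, so they
account for $Q^{d+g}(1+O(Q^{-1/2}))$ members. Since $d+g=n^2(g-1)+1$, the first part
follows. For the second, twist the representations so that they all have the same
central character. Their spherical vectors are linearly independent, and are
determined by their values on $O(Q^{a^2(g-1)+1-g})$ bundles.
\end{proof}

\subsection{Degrees of Eisenstein series}
Let $n=n_1+\dots+n_s$ with $s\ge2$. Let $\sigma=(\sigma_1,\dots,\sigma_s)$, where
$\sigma_i$ is a unitary unramified cuspidal representation of $\GL(n_i,\A)$ with
spherical vector $\varphi_i$. For a vector bundle $\cV$ of rank $n$ and
$z\in(\C^\times)^s$ put
\[
\Eis(\sigma,z;\cV)=\sum_{0=\cV_0\subset\dots\subset\cV_s=\cV}
Q^{\frac12\sum_{i<j}(n_jd_i-n_id_j)}\prod_{i=1}^s\varphi_i(\cV_i/\cV_{i-1})\,z_i^{d_i}.
\]
The sum is over flags of subbundles with $\cV_i/\cV_{i-1}$ of rank $n_i$, and $d_i$
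is the degree of this quotient. We recall the following facts from \cite[IV.1]{MW}.
The series converges when all $\abs{z_i/z_{i+1}}$ are large, and it is a rational
function of $z$. For a permutation $\tau$ it satisfies
\begin{equation}\label{eq: functional}
\Eis(\sigma,z;\cV)=c_\tau(z)\Eis(\tau\sigma,\tau z;\cV).
\end{equation}
Here $c_\tau(z)$ is the scalar by which the intertwining operator acts on spherical
vectors. Up to a constant it is the product, over the pairs $i<j$ inverted by $\tau$,
of the normalizing factors $n_{ij}(z_j/z_i)$, where
\[
n_{ij}(Q^{-u})=\frac{L(u,\sigma_i\times\sigma_j^\vee)}{L(u+1,\sigma_i\times\sigma_j^\vee)}.
\]
Finally, the singularities of the series are those of its constant terms
\cite[I.4.10]{MW}: if $R$ is a Laurent polynomial such that every $Rc_\tau$ is regular
on $(\C^\times)^s$, then $R\Eis(\sigma,\cdot\,;\cV)$ is regular there too.

By the cohomological expression for the Rankin--Selberg $L$-functions, the degree of
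the rational function $n_{ij}$ is bounded in terms of $n$ and $g$. This takes the
place of the properties (TWN) and (BD) of \cite{FLM}.

\begin{lemma}\label{lem: degree}
Let $\cV$ range over the vector bundles of degree one lying over $S(k_m)$. The
coefficients of the series $\Eis(\sigma,z;\cV)$, viewed as functions of $\cV$, span a
space of dimension $O(1)$.
\end{lemma}

\begin{proof}
Let $R$ be the product of the denominators of the $n_{ij}(z_j/z_i)$, $i<j$. Then
$R\Eis(\sigma,\cdot\,;\cV)$ is a Laurent polynomial. We bound its exponents. Below,
$C$ denotes constants which depend only on $n$ and $S$.

Let $\xi\in\Z^s$ have distinct entries, and let $\tau$ put them in decreasing order.
Substitute $z_i=a_iy^{\xi_i}$ with general $a_i\in\C^\times$, and let $y\to\infty$.
The series $\Eis(\tau\sigma,\tau z;\cV)$ then converges. Its exponents satisfy
$d_1+\dots+d_s=1$ and $d_1+\dots+d_j\le C$ for all $j$, since the degrees of the
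subbundles of $\cV$ are bounded above. By partial summation it has a pole of order at
most $C\norm\xi$ at $y=\infty$. The same is true of $Rc_\tau$, because the degrees of
the $n_{ij}$ are bounded. By \eqref{eq: functional}, every exponent $e$ of
$R\Eis(\sigma,\cdot\,;\cV)$ satisfies $\sum_i\xi_ie_i\le C\norm\xi$. As $\xi$ was
arbitrary, $\norm e\le C$. Thus
\[
\Eis(\sigma,z;\cV)=R(z)^{-1}\sum_{\norm e\le C}\psi_e(\cV)z^e,
\]
and all coefficients lie in the span of the functions $\psi_e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: spectral}]
Let $\Pi_m'\supset\Pi_m^*$ be the set of $\pi$ with $E_\pi$ geometrically irreducible.
Let $\mathcal E\subset L^2(\Bun(k_m))$ be the orthogonal complement of the $f_\pi$,
$\pi\in\Pi_m'$. We first show that the restriction of $\mathcal E$ to $S(k_m)$ has
dimension $O(Q^{d-1})$.

The complement of the cusp forms is the closed span of the pseudo-Eisenstein series
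\cite[II.1, II.2]{MW}. On $\Bun^1$ these are linear combinations of coefficients of
series $\Eis(\sigma,z;\cdot)$ for which the product of the central characters of the
$\sigma_i$ is trivial on $\Pic^0(k_m)$. Twisting $\sigma_i$ by $z^{\deg}$ only rescales
the coefficients. By Lemma \ref{lem: count}, the number of $\sigma$ up to such twists
is $O(Q^e)$, where
\begin{equation}\label{eq: exponent}
e=(s-1)g+\sum_i(n_i^2-1)(g-1)=d-\Bigl(n^2-\sum_in_i^2\Bigr)(g-1)+s-1\le d-1.
\end{equation}
By Lemma \ref{lem: degree}, each $\sigma$ contributes a space of bounded dimension.
Next, if $\pi\in\Pi_m\setminus\Pi_m'$, then $E_\pi$ is induced from a local system of
rank $n/s$ on $X_{ms}$ for some $s\ge2$. The determinant of the latter is trivial on
$\Pic^0(k_m)$, which leaves $O(Q^{(s-1)g})$ choices for its restriction to
$\Pic^0(k_{ms})$. Lemma \ref{lem: count}, applied over $k_{ms}$, gives the exponent
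\eqref{eq: exponent} with all $n_i=n/s$. Hence
$\abs{\Pi_m\setminus\Pi_m'}\ll Q^{d-1}$, and the bound on the dimension follows.

The compression to $S(k_m)$ of the projector onto $\mathcal E$ has norm at most one,
so its trace is at most its rank. Therefore
\begin{equation}\label{eq: defect}
0\le\abs{S(k_m)}-\sum_{\pi\in\Pi_m'}w_\pi\ll Q^{d-1}.
\end{equation}

We may replace $\Pi_m'$ by $\Pi_m^*$ in \eqref{eq: defect}. For the standard and the
adjoint representation the two sets coincide. Otherwise, let
$\pi\in\Pi_m'\setminus\Pi_m^*$. Since $r(E_\pi)$ is geometrically semisimple,
$H^2(\bar X,r(E_\pi))$ is non-zero. Its dimension is at most $\dim r$, and its
Frobenius eigenvalues have absolute value $Q$. By Newton's identities and
\eqref{eq: lefschetz}, for large $m$ there is $j\le\dim r$ with
$\abs{\hat h_j(\pi)}\gg Q^j$. Bessel's inequality and \eqref{eq: second} now give
$\sum_{\pi\in\Pi_m'\setminus\Pi_m^*}\abs{f_\pi(\cV)}^2\ll Q^{-1}$ for each
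$\cV\in S(k_m)$, as required. The first assertion of the proposition follows, because
\[
\norm{p_m}_2^2=\sprod{p_m}{\one_\Delta}=Q^{-d}\sum_{\pi\in\Pi_m^*}w_\pi .
\]

For $\pi\in\Pi_m'$ the twists of $\pi$ by $\zeta^{\deg}$, $\zeta^n=1$, are distinct and
hence orthogonal. So $\abs{f_\pi}^2$ has mass $1/n$ on each component of $\Bun$, and
$\frac1n-w_\pi\ge0$ is its mass on $\Bun^1\setminus S$. By Bessel's inequality each
isomorphism class contributes at most one to the sum of these masses. Lemma
\ref{lem: count} yields $\sum_{\pi\in\Pi_m'}(\frac1n-w_\pi)\ll Q^{d-1/2}$. Together with
\eqref{eq: defect} for $\Pi_m'$ and for $\Pi_m^*$, this proves the remaining assertions.
\end{proof}

\section{Review of Hecke functors and eigensheaves}\label{sec: review}

We collect here the sheaf-theoretic results which will be needed. Put
$\fY=S\times\Bun$. A complex on $\fY$ is always bounded and constructible on each
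quasi-compact open substack. The space of morphisms between two complexes is the
inverse limit of the finite-dimensional spaces of morphisms on these substacks. For
the trace formula and the theory of weights on stacks we refer to \cite{Beh,Sun1,Sun2}.

\subsection{Trace functions}
For a complex $\cM$ defined over $k$, let $t_\cM$ be $(-1)^d$ times its trace function
on $\fU(k_m)$. Let $\cP$ and $\cP'$ be perverse sheaves on $\fU$ which are pure of
weight $d$. The orthogonality relations state that
\begin{equation}\label{eq: orthogonality}
\sprod{t_\cP}{t_{\cP'}}=\sum_{i=1}^a\alpha_i^m+O(Q^{-1/2}),
\qquad a=\dim\Hom_{\bar k}(\cP',\cP),
\end{equation}
for certain numbers $\alpha_i$ of absolute value one. For schemes see
\cite[\S\S1.7--1.8]{Kat05}. To pass to $\fU$, add a sufficiently deep level structure.
This gives a scheme which is a torsor over $\fU$ under a smooth connected group. The
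shifted pullback is fully faithful on perverse sheaves, and Lang's theorem compares
the two sums.

Let $\delta$ be the intermediate extension to $\fY$ of the sheaf $\Ql[d]$ on the
diagonal of $S\times S$. It is geometrically simple and pure of weight $d$. The
function $t_\delta$ equals one on the diagonal, so \eqref{eq: orthogonality} gives
\begin{equation}\label{eq: delta}
\norm{t_\delta-\one_\Delta}_2^2=\norm{t_\delta}_2^2-\norm{\one_\Delta}_2^2\ll Q^{-1/2}.
\end{equation}

\subsection{Hecke functors}
For a finite set $I$ and a representation $W$ of $\SL(n)^I$, the geometric Satake
equivalence \cite{MV} defines a Hecke functor $H_{I,W}$ from complexes on $\fY$ to
complexes on $X^I\times\fY$, acting in the variable $\Bun$ (see \cite[\S2]{Gai07}). It
is normalized so that it preserves weights and is the pullback when $W$ is trivial. It
is functorial in $W$. Composition of Hecke functors corresponds to the exterior tensor
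product, and pullback along the map $X^J\to X^I$ defined by $I\to J$ corresponds to
restriction of representations.

Let $\pr:X\times\fY\to\fY$ be the projection, and define endofunctors
\[
H\cM=\pr_*(H_r\cM)[1](\tfrac12),\qquad H^\vee\cM=\pr_*(H_{r^\vee}\cM)[1](\tfrac12).
\]
By a \emph{word} $w$ we mean a composition of copies of $H$ and $H^\vee$. The word
obtained by exchanging the two letters is denoted by $w^\vee$.

\begin{lemma}\label{lem: decomposition}
For every word $w$ the complex $w\delta$ is pure of weight $d$. Over $\bar k$ it is the
direct sum of a complex $\cN$ which vanishes on $\fU$ and of finitely many complexes
$\cL[-j]$, with $\cL$ simple perverse and non-zero on $\fU$. If $\cL[-j]$ occurs among
the latter, then so does $\cL[j]$.
\end{lemma}

\begin{proof}
The complex $w\delta$ is the direct image of a pure perverse sheaf of weight $d$ on an
iterated Hecke stack. The morphism is representable with fibers of bounded dimension,
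and it is projective over every quasi-compact open substack of $\fY$. Over such a
substack the decomposition theorem and the relative hard Lefschetz theorem apply
(\cite[5.3.8, 5.4.5, 5.4.10]{BBD}, \cite{Sun2}). The isomorphisms
$w\delta\simeq\bigoplus_j\pH^j(w\delta)[-j]$ inducing the identity on perverse
cohomology form an inverse system of non-empty finite-dimensional affine spaces. So
one exists on $\fY$. Finally, $\pH^j(w\delta)$ is canonically the sum of the
intermediate extension of its restriction to $\fU$ and of a perverse sheaf vanishing on
$\fU$, because this holds on every quasi-compact open substack containing $\fU$.
\end{proof}

\subsection{Eigensheaves}

\begin{theorem}[Drinfeld \cite{Dri83}, Frenkel--Gaitsgory--Vilonen \cite{FGV},
Gaitsgory \cite{Gai04}]\label{thm: eigensheaf}
Let $\pi\in\Pi_m$, with $E_\pi$ geometrically irreducible. There is a cuspidal perverse
sheaf $\cA_\pi$ on $\Bun\otimes k_m$ whose trace function on $\Bun(k_m)$ is a non-zero
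multiple of $f_\pi$, and which is a Hecke eigensheaf with eigenvalue $E_\pi$. That is,
the Hecke functor for $(I,W)$ takes $\cA_\pi$ to $W(E_\pi)\boxtimes\cA_\pi$,
functorially in $W$ and compatibly with composition and with maps of finite sets.
\end{theorem}

The theorem is stated in these references for $\GL(n)$. The compatibilities for general
$(I,W)$ follow from those for the iterates of the first Hecke functor, by restricting
to diagonals and applying Schur functors (see \cite[\S1]{FGV} and \cite{Gai07}). The
Hecke functor for the determinant is the twist by $\cO_X(x)$. Since $\det E_\pi$ is
trivial, the sheaf is equivariant under the Picard stack and descends to $\Bun$.
Cuspidality implies that the stalks of $\cA_\pi$ vanish outside $\Bun_0$, by the same
argument as for functions (cf.~\cite[\S9]{FGV}).

For $\pi\in\Pi_m^*$ and $\cV\in S(k_m)$ define a functor on complexes on
$\fY\otimes\bar k$ by
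\[
\omega^i(\cM)=\omega^i_{\pi,\cV}(\cM)
=H^i_c\bigl(\Bun_0\otimes\bar k,\ \cM|_{\{\cV\}\times\Bun_0}\otimes\cA_\pi\bigr).
\]
These spaces are finite-dimensional, vanish for large $i$, and depend only on
$\cM|_\fU$. If $\cM$ is defined over $k$, the alternating sum of the traces of
Frobenius on them converges, and it equals
\begin{equation}\label{eq: trace}
(t_\cM f_\pi)(\cV):=\sum_{\cV'\in\Bun_0(k_m)}
\frac{t_\cM(\cV,\cV')f_\pi(\cV')}{\abs{\Aut\cV'}}
\end{equation}
up to a non-zero factor which depends only on $\pi$.

We let the Hecke correspondences act on $\fY$ in the direction opposite to the one in
Theorem \ref{thm: eigensheaf}. The projection formula then moves $H_{I,W}$ from $\cM$
to $\cA_\pi$. The cohomology of $r(E_\pi)$ and of $r^\vee(E_\pi)$ is concentrated in
degree one. Hence we obtain isomorphisms
\begin{equation}\label{eq: eigen}
\omega^i(w\cM)\simeq V_w\otimes\omega^i(\cM),
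\end{equation}
natural in $\cM$ and compatible with Frobenius and with composition of words. Here
$V=V_\pi$, and $V_w$ is the tensor product obtained from $w$ by replacing $H$ by $V$
and $H^\vee$ by $V^\vee$.

\subsection{Diagrams}\label{subsec: diagrams}
There are three basic natural transformations between words, all defined over $k$.
\begin{itemize}
\item Permuting the factors of $X^I$ permutes the letters of a word.
\item Restriction to the diagonal of $X^2$, the map $r^\vee\otimes r\to\one$ and the
trace map of $X$ give a transformation $H^\vee H\to\mathrm{Id}$.
\item Pullback to $X$, the map $\one\to r^\vee\otimes r$ and the class of the diagonal
give a transformation $\mathrm{Id}\to H^\vee H$.
\end{itemize}
Under \eqref{eq: eigen} they act only on the factor $V_w$. Up to universal signs, which
we absorb into their definition, they induce the permutation of tensor factors, the
Poincar\'e pairing $V^\vee\otimes V\to\C$, and its dual $\C\to V^\vee\otimes V$. If $r$
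is self-dual we also have an isomorphism $H^\vee\simeq H$, which induces the bilinear
form on $V$. A \emph{diagram} is a linear combination of compositions of these
transformations.

Let $\Gamma$ be $\GL(V)$, $\mathrm O(V)$ or $\Sp(V)$, according as $r$ is not
self-dual, symplectic or orthogonal. Its commutator subgroup $\Gamma'$ is the
complexification of $\cG_r$ and contains $\Theta_\pi$. We identify all the spaces
$V_\pi$, with their bilinear forms in the self-dual case. By the first fundamental
theorem of invariant theory, \emph{every $\Gamma$-equivariant map $V_w\to V_{w'}$ is
induced by a diagram $w\to w'$, which is independent of $m$, $\pi$ and $\cV$.}

\section{Closed systems of tensors}\label{sec: tensors}

This section is purely algebraic. Let $V$ and $\Gamma$ be as above, and let
$\Omega\ne0$ be a finite-dimensional vector space. Elements of the spaces
$V_w\otimes\End\Omega$ are multiplied by the rule
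$(v\otimes a)(v'\otimes a')=v\otimes v'\otimes aa'$.

\begin{definition}\label{def: closed}
A collection of subspaces $I_w\subset V_w\otimes\End\Omega$, indexed by the words, is a
\emph{closed system} if the following conditions hold.
\begin{enumerate}
\item For the empty word, $I_\emptyset=\C\cdot1$.
\item $(u\otimes1)I_w\subset I_{w'}$ for every $\Gamma$-equivariant map $u:V_w\to V_{w'}$.
\item $I_wI_{w'}\subset I_{ww'}$.
\item For every non-zero $x\in I_w$ there is $y\in I_{w^\vee}$ such that the
contraction $V_w^\vee\otimes V_w\to\C$ takes $yx$ to $1\in\End\Omega$.
\end{enumerate}
\end{definition}

For $\dim\Omega=1$ the next result is a form of Tannaka duality. The general case is an
algebraic counterpart of known descriptions of ergodic actions of compact groups
\cite{Was} and of module categories over the representations of a finite group
\cite{Ost}. We include a proof.

\begin{proposition}\label{prop: tannaka}
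For every closed system there are a reductive subgroup $K\subset\Gamma$, an action of
$K$ by automorphisms on a matrix algebra $\End\Omega_0\ne0$, and isomorphisms
\[
I_w\simeq(V_w\otimes\End\Omega_0)^K
\]
compatible with all $\Gamma$-equivariant maps $V_w\to V_{w'}$.
\end{proposition}

\begin{proof}
Let $\Gamma$ act on its coordinate ring $\C[\Gamma]$ by left translation. Identify
$V_w\otimes\End\Omega$ with $\Hom_\Gamma(V_w^\vee,\C[\Gamma]\otimes\End\Omega)$, by
letting $x$ send $\xi$ to the function $\gamma\mapsto(\xi\gamma\otimes1)x$. Let $B$ be
the sum of the images of all $x\in I_w$, for all $w$. By (1) and (3) it is a
$\Gamma$-stable unital algebra of functions $\Gamma\to\End\Omega$. It is a quotient of
a direct sum of representations $V_{w'}^\vee$, and any equivariant map
$V_w^\vee\to B$ lifts to this sum. Hence (2) gives
\begin{equation}\label{eq: multiplicity}
\Hom_\Gamma(V_w^\vee,B)=I_w .
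\end{equation}
Every irreducible representation of $\Gamma$ occurs in some $V_w^\vee$. So a non-zero
$\Gamma$-stable ideal of $B$ contains the image of a non-zero $x\in I_w$, and by (4) it
contains $1$. Thus $B$ has no $\Gamma$-stable ideals other than $0$ and $B$.

The algebra of values $\{f(\gamma):f\in B\}$ does not depend on $\gamma$. Let
$\Omega_0$ be a simple subquotient of $\Omega$ under this algebra. The induced
homomorphism $B\to\C[\Gamma]\otimes\End\Omega_0$ is equivariant, hence injective, and
we regard it as an inclusion. By Burnside's theorem, evaluation at any point maps $B$
onto $\End\Omega_0$. In particular, the center of $B$ is $Z=B\cap\C[\Gamma]$.

Let $\int$ be the normalized invariant linear form on $\C[\Gamma]$, and consider the
pairing $\int\tr(ff')$ on $\C[\Gamma]\otimes\End\Omega_0$. The radical of its
restriction to $B$ is a stable ideal not containing $1$, so it is zero. As the isotypic
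components are finite-dimensional, there is an orthogonal projection $P$ onto $B$, and
it is $B$-linear on both sides. Consequently $P(\C[\Gamma])=Z$. This has two
consequences. First, a non-zero stable ideal $J$ of $Z$ generates the unit ideal of
$\C[\Gamma]$, and applying $P$ gives $J=Z$. Second, for $f\in B$ the function $\tr f$
is orthogonal to $\ker P\cap\C[\Gamma]$, and therefore $\tr f\in Z$.

Let $K$ be the group of all $\kappa\in\Gamma$ which fix $Z$ pointwise under right
translation. Choose a finitely generated stable subalgebra $Z_1\subset Z$ which defines
the same group. Then $\Gamma/K$ is a dense open orbit in $\Spec Z_1$. The ideal of its
complement generates the unit ideal of $Z$, so $\Spec Z$ maps into this orbit. The
composite $\Gamma/K\to\Spec Z\to\Gamma/K$ is the identity. It follows that $\Gamma/K$
is affine and that $Z=\C[\Gamma/K]$. By Matsushima's criterion, $K$ is reductive.

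Since $\tr f\in Z$, the irreducible representations $f\mapsto f(\kappa)$ of $B$, for
$\kappa\in K$, all have the same character. They are therefore equivalent. This defines
an algebraic action $\alpha$ of $K$ on $\End\Omega_0$ such that
$f(\gamma\kappa)=\alpha(\kappa)^{-1}f(\gamma)$ for all $f\in B$. Thus $B$ is a
$Z$-module of sections of the associated vector bundle on the affine variety
$\Gamma/K$. It generates every fiber, so it contains all sections. Now apply
\eqref{eq: multiplicity} and Frobenius reciprocity.
\end{proof}

To identify $K$ we use Larsen's conjecture, which was proved by Guralnick and Tiep. The
following is a special case of \cite[Theorem 1.4]{GT}.

\begin{theorem}[Guralnick--Tiep]\label{thm: GT}
Let $\dim V\ge8$, and let $K$ be a closed subgroup of $\Gamma$ with reductive identity
component. If $\End_K(V^{\otimes4})=\End_\Gamma(V^{\otimes4})$, then $K\supset\Gamma'$.
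\end{theorem}

In our situation $\dim V=N\ge8$, and $\End_\Gamma(V^{\otimes4})$ has dimension $M$. A
basis is given by the $24$ permutations or by the $105$ pairings of eight points.

\begin{corollary}\label{cor: large}
In Proposition \ref{prop: tannaka}, suppose that
$\dim(\End(V^{\otimes4})\otimes\End\Omega_0)^K\le M$. Then
$(\rho\otimes\End\Omega_0)^K=0$ for every representation $\rho$ of $\Gamma$ without
non-zero $\Gamma'$-invariants.
\end{corollary}

\begin{proof}
Write $\End\Omega_0=\C\oplus\mathfrak{sl}(\Omega_0)$. The first summand already
contributes at least $M$ to the dimension. Hence $K\supset\Gamma'$ by Theorem
\ref{thm: GT}, and the second summand contributes nothing. Suppose that the connected
group $\Gamma'$ acts non-trivially on $\End\Omega_0$. The derivative of the action is a
non-zero $K$-equivariant map $\operatorname{Lie}\Gamma'\to\mathfrak{sl}(\Omega_0)$. But
$\operatorname{Lie}\Gamma'$ is a self-dual summand of $\End(V^{\otimes4})$, so this is
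a contradiction. Therefore $(\rho\otimes\End\Omega_0)^{\Gamma'}=0$.
\end{proof}

\section{Equidistribution}\label{sec: equidistribution}

We return to the complexes $w\delta$. Their constituents in non-zero perverse degrees
can have trace functions of very large norm. The first step is to show that these
constituents do not act on our family. Hard Lefschetz is used for a similar purpose in
\cite{Gai04} and, for abelian varieties, in \cite{KW}.

\begin{lemma}\label{lem: shifted}
Let $\cL[-j]$ be a summand of $w\delta$ as in Lemma \ref{lem: decomposition}, with
$j\ne0$. Then $\omega^i_{\pi,\cV}(\cL)=0$ for all $i$ and $m$, all $\pi\in\Pi_m^*$ and
all $\cV\in S(k_m)$.
\end{lemma}

\begin{proof}
Let $e\in\End(w\delta)$ be the idempotent defining the summand. Consider the composite
\[
\delta\longrightarrow w^\vee w\delta\xrightarrow{\ w^\vee(e)\ }
w^\vee w\delta\longrightarrow\delta,
\]
where the outer arrows are diagrams inducing the canonical maps
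$\C\to V_w^\vee\otimes V_w\to\C$. Since $\delta$ is simple, the composite is a scalar
$\tau$. By \eqref{eq: eigen}, its image under $\omega^i$ is the partial trace over
$V_w$ of the endomorphism $\omega^i(e)$ of $V_w\otimes\omega^i(\delta)$. Taking the
full trace, we get
\[
\dim\omega^{i-j}(\cL)=\tau\dim\omega^i(\delta)\qquad\text{for all }i.
\]
The summand $\cL[j]$ gives in the same way
$\dim\omega^{i+j}(\cL)=\tau'\dim\omega^i(\delta)$, with another scalar $\tau'$. Suppose
that some $\omega^i(\cL)$ is non-zero, and let $i_0$ be the largest such index. Then
$\tau$ and $\tau'$ are non-zero, and the largest $i$ with $\omega^i(\delta)\ne0$ equals
both $i_0+j$ and $i_0-j$. This contradicts $j\ne0$.
\end{proof}

Put $M_w=\Hom_{\bar k}(\delta,\pH^0(w\delta))$. This is the multiplicity space of
$\delta$ in $w\delta$. A diagram $w\to w'$ induces a linear map $M_w\to M_{w'}$.

\begin{proposition}\label{prop: group}
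There are a reductive subgroup $K\subset\Gamma$, an action of $K$ on a matrix algebra
$\End\Omega_0\ne0$, and isomorphisms $M_w\simeq(V_w\otimes\End\Omega_0)^K$ which are
compatible with all diagrams.
\end{proposition}

\begin{proof}
By Proposition \ref{prop: spectral} and \eqref{eq: delta}, we have
$\sprod{t_\delta}{p_m}\to1$. For large $m$ there are thus $\pi\in\Pi_m^*$ and
$\cV\in S(k_m)$ with $(t_\delta f_\pi)(\cV)\ne0$. By \eqref{eq: trace} we can fix $i$
such that $\Omega=\omega^i_{\pi,\cV}(\delta)\ne0$. Let $I_w$ be the image of
\[
\omega^i:\Hom_{\bar k}(\delta,w\delta)\longrightarrow
\Hom(\Omega,V_w\otimes\Omega)=V_w\otimes\End\Omega .
\]

Decompose a morphism $x:\delta\to w\delta$ according to Lemma \ref{lem: decomposition}.
Its components in $\cN$ and in the summands $\cL[-j]$ with $j\ne0$ are killed by
$\omega^i$, the latter by Lemma \ref{lem: shifted}. Its components in the unshifted
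summands $\cL\not\simeq\delta$ are zero. The remaining component is $\pH^0(x)\in M_w$.
If it is non-zero, then $x$ has a left inverse, and so $\omega^i(x)\ne0$. Hence the
surjections of $\Hom_{\bar k}(\delta,w\delta)$ onto $M_w$ and onto $I_w$ have the same
kernel. This gives isomorphisms $M_w\simeq I_w$ compatible with diagrams.

By Proposition \ref{prop: tannaka}, it remains to check the conditions of Definition
\ref{def: closed}. Condition (1) holds because $\delta$ is simple, and (2) holds by
\S\ref{subsec: diagrams}. Given $x:\delta\to w\delta$ and $y:\delta\to w'\delta$, the
image of $w'(x)\circ y$ is the product $\omega^i(x)\omega^i(y)$, up to a permutation of
the tensor factors. This proves (3). For (4), suppose that $\omega^i(x)\ne0$, and let
$x':w\delta\to\delta$ be a left inverse of $x$. The composite
\[
\delta\longrightarrow w^\vee w\delta\xrightarrow{\ w^\vee(x')\ }w^\vee\delta
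\]
has image $\omega^i(x')\in\Hom(V_w\otimes\Omega,\Omega)=V_w^\vee\otimes\End\Omega$. The
contraction of its product with $\omega^i(x)$ is $\omega^i(x'\circ x)=1$.
\end{proof}

We fix $K$ and $\Omega_0$ as in the proposition. The spectral limit property now
converts multiplicities into averages over the family.

\begin{theorem}\label{thm: averages}
Let $\rho$ be a $\Gamma$-stable summand of some $V_w$, and let
$a=\dim(\rho\otimes\End\Omega_0)^K$. There are numbers $\alpha_1,\dots,\alpha_a$ of
absolute value one such that
\[
\frac1{\abs{\Pi_m^*}}\sum_{\pi\in\Pi_m^*}\tr\rho(\Theta_\pi)
=\sum_{i=1}^a\alpha_i^m+O(Q^{-1/4}).
\]
\end{theorem}

\begin{proof}
Choose a diagram $u:w\to w$ which induces a projector of $V_w$ onto $\rho$. It defines
an element of the finite-dimensional algebra of endomorphisms of $w\delta|_\fU$ over
$k$. Its spectral idempotent for the eigenvalue $1$ cuts out a direct summand $\cM$ of
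$w\delta|_\fU$, and
\begin{equation}\label{eq: summand}
\omega^i_{\pi,\cV}(\cM)\simeq\rho\otimes\omega^i_{\pi,\cV}(\delta),
\end{equation}
where Frobenius acts on the first factor by $\rho(\Theta_\pi)$. The perverse sheaf
$\cP=\pH^0(\cM)$ is pure of weight $d$. By Proposition \ref{prop: group} it contains
$\delta$ with geometric multiplicity $a$. We compute in two ways the quantity
\[
\sprod{t_\cM}{p_m}=Q^{-d}\sum_{\pi\in\Pi_m^*}(t_\cM f_\pi,f_\pi)_S,
\]
where $(\cdot,\cdot)_S$ is the standard inner product of functions on $S(k_m)$.

By Lemma \ref{lem: shifted} and \eqref{eq: trace}, the sheaves $\pH^j(\cM)$ with
$j\ne0$ contribute nothing to $t_\cM f_\pi$. Moreover, $\norm{t_\cP}_2\ll1$ by
\eqref{eq: orthogonality}, and $\norm{p_m-t_\delta}_2\ll Q^{-1/4}$ by Proposition
\ref{prop: spectral} and \eqref{eq: delta}. Therefore
\[
\sprod{t_\cM}{p_m}=\sprod{t_\cP}{p_m}=\sprod{t_\cP}{t_\delta}+O(Q^{-1/4})
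=\sum_{i=1}^a\alpha_i^m+O(Q^{-1/4}).
\]

On the other hand, \eqref{eq: summand} gives
$t_\cM f_\pi=\tr\rho(\Theta_\pi)\,t_\delta f_\pi$, and
\[
(t_\delta f_\pi,f_\pi)_S=w_\pi+((t_\delta-\one_\Delta)f_\pi,f_\pi)_S .
\]
By the inequalities of Cauchy--Schwarz and Bessel,
\[
\sum_{\pi\in\Pi_m^*}\abs{((t_\delta-\one_\Delta)f_\pi,f_\pi)_S}
\le\abs{\Pi_m^*}^{1/2}\,Q^{d/2}\,\norm{t_\delta-\one_\Delta}_2\ll Q^{d-1/4}.
\]
Since $\abs{\tr\rho(\Theta_\pi)}\le\dim\rho$, Proposition \ref{prop: spectral} yields
\[
\sprod{t_\cM}{p_m}=\frac1{nQ^d}\sum_{\pi\in\Pi_m^*}\tr\rho(\Theta_\pi)+O(Q^{-1/4}),
\]
and it allows us to replace $nQ^d$ by $\abs{\Pi_m^*}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The first assertion is contained in Proposition \ref{prop: spectral}. By Bessel's
inequality, \eqref{eq: lefschetz} and \eqref{eq: eighth},
\[
\sum_{\pi\in\Pi_m^*}w_\pi\abs{\tr\Theta_\pi}^8
\le Q^{-4}\sum_{\cV\in S(k_m)}\norm{T(h_1)^4\one_\cV}^2=(M+o(1))\,Q^d .
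\]
As $\abs{\tr\Theta_\pi}\le N$, Proposition \ref{prop: spectral} removes the weights:
\[
\limsup_{m\to\infty}\frac1{\abs{\Pi_m^*}}\sum_{\pi\in\Pi_m^*}\abs{\tr\Theta_\pi}^8\le M .
\]
Apply Theorem \ref{thm: averages} to $\rho=\End(V^{\otimes4})$. There are arbitrarily
large $m$ for which all $\alpha_i^m$ are as close to $1$ as we wish. Hence
$\dim(\End(V^{\otimes4})\otimes\End\Omega_0)^K\le M$, and Corollary \ref{cor: large}
applies.

Now let $\rho$ be an irreducible representation of $\Gamma$. If it has no non-zero
$\Gamma'$-invariants, then $a=0$ in Theorem \ref{thm: averages}, and the average of
$\tr\rho(\Theta_\pi)$ is $O(Q^{-1/4})$. Otherwise $\rho$ is a character of the abelian
group $\Gamma/\Gamma'$, and $\rho(\Theta_\pi)=1$ for all $\pi\in\Pi_m^*$. In both cases
the average is $\int_{\cG_r}\tr\rho(\gamma)\,d\gamma+O(Q^{-1/4})$. Restricting
representations of $\GL(N)$ to $\Gamma$, we obtain the theorem for the characters of
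$\mathrm U(N)$. By the Peter--Weyl theorem these span a dense subspace of the
continuous class functions, and the general case follows.
\end{proof}

\end{document}
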